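\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\def\Supp{\operatorname{Supp}}
\def\CT{\operatorname{CT}}
\def\mc{\operatorname{mc}}
\def\MC{\operatorname{MC}}
\def\wt{\operatorname{wt}}
\def\Span{\operatorname{span}}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cO{\mathcal O}

\begin{document}

\title{Non-vanishing of Structure Constants of Interpolation Macdonald and Jack Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Interpolation Macdonald and Jack polynomials deform the factorial Schur polynomials. We determine which of their structure constants are zero. A structure constant is non-zero exactly when the corresponding equivariant Littlewood--Richardson coefficient is. The same holds when the two factors are built from different grids, and for Okounkov's interpolation polynomials of type $BC$. For Jack polynomials, this is the non-vanishing statement predicted by the positivity conjecture of Alexandersson and F\'eray,  and its top degree part was conjectured by Stanley. As consequences, all these coefficients are governed by Horn's inequalities, are saturated, and can be tested for vanishing in strongly polynomial time. The main tool is a vanishing theorem for constant terms attached to quivers, which we prove with motivic Chern classes on arc spaces.
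\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $n\geq 1$, and let $\mathbb P$ denote the set of partitions with at most $n$ parts. The Macdonald polynomials $P_\lambda(x)=P_\lambda(x_1,\dots,x_n;q,t)$, $\lambda\in\mathbb P$, form a basis of the symmetric polynomials over $\mathbb Q(q,t)$ \cite[Chapter VI]{Mac}. Their structure constants are defined by
$$P_\lambda(x)\cdot P_\mu(x)=\sum_{\nu\in\mathbb P}f_{\lambda,\mu}^\nu\cdot P_\nu(x).$$
At $t=q$ they become the Littlewood--Richardson (LR) coefficients $c_{\lambda,\mu}^\nu$.

Knop \cite{Knop}, Sahi \cite{Sahi96} and Okounkov \cite{Ok98} introduced an inhomogeneous version of this basis. For $\kappa\in\mathbb P$, put $\bar\kappa=(q^{\kappa_1}t^{n-1},q^{\kappa_2}t^{n-2},\dots,q^{\kappa_n})$. The \emph{interpolation Macdonald polynomial} $I_\lambda(x)$ is the symmetric polynomial with top degree part $P_\lambda(x)$ that vanishes at $\bar\kappa$ whenever $\kappa\not\supseteq\lambda$. Rescaling the grid by a new variable $a$ gives $I_\lambda(x;a)=a^{|\lambda|}I_\lambda(x/a)$. We study the expansion
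\begin{equation}\label{eq:main}
I_\lambda(x;a)\cdot I_\mu(x)=\sum_{\nu\in\mathbb P}f_{\lambda,\mu}^\nu(a)\cdot I_\nu(x).
\end{equation}
Thus the $f_{\lambda,\mu}^\nu(1)$ are the structure constants of the interpolation polynomials, and $f_{\lambda,\mu}^\nu(a)=f_{\lambda,\mu}^\nu$ when $|\nu|=|\lambda|+|\mu|$.

At $t=q$, the expansion \eqref{eq:main} is an instance of the product of factorial Schur polynomials considered by Molev and Sagan \cite{MS}:
\begin{equation}\label{eq:MS}
s_\lambda(x|y)\cdot s_\mu(x|z)=\sum_{\nu\in\mathbb P}c_{\lambda,\mu}^\nu(z;y)\cdot s_\nu(x|z).
\end{equation}
In Schubert calculus, $c_{\lambda,\mu}^\nu$, $c_{\lambda,\mu}^\nu(z;z)$ and $c_{\lambda,\mu}^\nu(z;y)$ are called the single, double and triple LR-coefficients. Their non-vanishing has been described in terms of Hermitian matrices. This is due to Klyachko \cite{Kly} and Knutson and Tao \cite{KT} in the single case, to Anderson, Richmond and Yong \cite{ARY} in the double case, and to Chen, Fan, Xiong and Yao \cite{CFXY} in the triple case.

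Far less is known away from $t=q$. The general formulas of Yip \cite{Yip} and Sahi \cite{Sahi11} contain signs, so they do not tell which coefficients are zero. For Jack polynomials, Stanley conjectured that the suitably normalized structure constants are polynomials in the Jack parameter $\alpha$ with non-negative coefficients, and that they vanish exactly when the LR-coefficients do \cite[Conjectures 8.3 and 8.4]{Sta}. Alexandersson and F\'eray \cite{AF} extended the positivity conjecture to interpolation Jack polynomials. Their conjecture predicts, in particular, that a structure constant vanishing at $\alpha=1$ vanishes identically.

We prove this prediction together with its Macdonald analogue. Define
\begin{align*}
\Supp^1_{q,t}(\lambda,\mu)&=\{\nu\in\mathbb P: f_{\lambda,\mu}^\nu\neq0\},\\
\Supp^2_{q,t}(\lambda,\mu)&=\{\nu\in\mathbb P: f_{\lambda,\mu}^\nu(1)\neq0\},\\
\Supp^3_{q,t}(\lambda,\mu)&=\{\nu\in\mathbb P: f_{\lambda,\mu}^\nu(a)\neq0\}.
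\end{align*}
Here and below, ``non-zero'' means non-zero as a rational function of the parameters. Let $\Supp^i(\lambda,\mu)$, $i=1,2,3$, be the corresponding sets for the single, double and triple LR-coefficients.

\begin{theorem}\label{thm:main}
For all $\lambda,\mu\in\mathbb P$ and $i=1,2,3$,
\begin{equation}\label{eq:supp}
\Supp^i_{q,t}(\lambda,\mu)=\Supp^i(\lambda,\mu).
\end{equation}
\end{theorem}

\begin{example}
Let $n=2$, $\lambda=(2)$ and $\mu=(1)$. Then
\begin{align*}
\Supp^1_{q,t}(\lambda,\mu)&=\{(3),(2,1)\},\\
\Supp^2_{q,t}(\lambda,\mu)&=\{(3),(2,1),(2)\},\\
\Supp^3_{q,t}(\lambda,\mu)&=\{(3),(2,1),(2),(1,1),(1)\}.
\end{align*}
\end{example}

\subsection{The ``$\subseteq$'' part via arc spaces}
The inclusion ``$\supseteq$'' in \eqref{eq:supp} comes from setting $t=q$ and using positivity of the LR-coefficients. The content of the theorem is that no new terms appear when $t$ moves away from $q$.

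To prove this, we attach a constant term of Macdonald type to any acyclic quiver, dimension vector and stability parameter. We show that it vanishes when there is no semistable representation (Theorem \ref{thm:quiver}). The constant term is one value of an additive invariant of varieties over the arc space of the space of representations. An elementary modification along a destabilizing subrepresentation, as in Langton's work \cite{Lan}, extracts a positive power of $q$ from this invariant. If every representation is unstable, this can be repeated indefinitely, so the invariant is zero.

The argument is modelled on the use of the instability stratification in Teleman's quantization theorem \cite{Tel}. Relations between Macdonald theory and arcs or quasi-maps go back to \cite{FGT,BFS}. To pass from homogeneous to inhomogeneous polynomials we use a triangular expansion, as was done for Schubert polynomials in \cite[Theorem 2.2]{CFXY}. Okounkov's binomial formula takes the place of the Cauchy formula used there.

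\subsection{Other interpolation families}
Single, double and triple coefficients can be defined for the other classical families of interpolation polynomials; see Sections \ref{sec:jack} and \ref{sec:BC}.

\begin{theorem}\label{thm:other}
The single, double and triple supports are equal to $\Supp^1(\lambda,\mu)$, $\Supp^2(\lambda,\mu)$ and $\Supp^3(\lambda,\mu)$ in the following cases as well.
\begin{enumerate}
\item The \emph{Jack case}, i.e., interpolation (or shifted) Jack polynomials.
\item The \emph{$BC$ case}, i.e., Okounkov's interpolation polynomials of type $BC$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:other}(1) concerns supports only. We do not prove the positivity conjectures of \cite{Sta,AF}.

\subsection{Applications to saturation and complexity}
For $N\geq1$, write $N\lambda=(N\lambda_1,\dots,N\lambda_n)$.

\begin{coro}\label{cor:sat}
Consider the single, double or triple coefficients of Macdonald, Jack or $BC$ type.
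\begin{enumerate}
\item The coefficient indexed by $(\lambda,\mu,\nu)$ is non-zero if and only if the one indexed by $(N\lambda,N\mu,N\nu)$ is non-zero.
\item Whether it is zero can be decided in strongly polynomial time, with $n$ part of the input.
\end{enumerate}
\end{coro}

For double LR-coefficients, part (2) is a theorem of Adve, Robichaux and Yong \cite{ARY19}.

Section \ref{sec:basic} collects the known facts that we use. Section \ref{sec:quiver} proves the vanishing theorem for quivers. Theorem \ref{thm:main} is proved in Section \ref{sec:mac}, and Theorem \ref{thm:other} in Sections \ref{sec:jack} and \ref{sec:BC}. Section \ref{sec:horn} gives the description by Horn's inequalities and proves Corollary \ref{cor:sat}.

\section{Basic Properties}\label{sec:basic}

Let $\mathbb S\supset\mathbb P$ be the set of weakly decreasing sequences in $\mathbb Z^n$. For $\kappa,\lambda\in\mathbb S$, we write $\kappa\subseteq\lambda$ if $\kappa_i\leq\lambda_i$ for all $i$. The identity
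\begin{equation}\label{eq:column}
P_{\kappa+(1^n)}(x)=x_1\cdots x_n\,P_\kappa(x)
\end{equation}
extends the definition of $P_\kappa$ to $\kappa\in\mathbb S$. This gives a basis of the symmetric Laurent polynomials. We have $P_\kappa(x^{-1})=P_{\kappa^*}(x)$, where $\kappa^*=(-\kappa_n,\dots,-\kappa_1)$. Put
$$\Lambda_\lambda=\Span\{P_\kappa:\kappa\in\mathbb S,\ \kappa\subseteq\lambda\}.$$
Spans are taken over the field of rational functions in all the parameters present.

For $\lambda,\mu\in\mathbb S$, let $\cH(\lambda,\mu)$ be the set of $\nu\in\mathbb S$ with the following property: there are $n\times n$ Hermitian matrices $A,B,C$ with spectra $\lambda,\mu,\nu$ such that $A+B-C$ is positive semidefinite.

\begin{lemma}\label{lem:mono}
Let $\lambda'\subseteq\lambda$, $\mu'\subseteq\mu$ and $\nu\subseteq\nu'$. If $\nu'\in\cH(\lambda',\mu')$, then $\nu\in\cH(\lambda,\mu)$.
\end{lemma}

\begin{proof}
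Take matrices for $(\lambda',\mu',\nu')$. Keeping their eigenvectors, raise the eigenvalues of the first two and lower those of the third.
\end{proof}

The three parts of the next theorem are taken from \cite{Kly,KT}, \cite[Theorem 1.3]{ARY} and \cite[Theorem 6.5]{CFXY}, respectively.

\begin{theorem}\label{thm:classical}
For $\lambda,\mu\in\mathbb P$,
\begin{align*}
\Supp^1(\lambda,\mu)&=\{\nu\in\mathbb P\cap\cH(\lambda,\mu):|\nu|=|\lambda|+|\mu|\},\\
\Supp^2(\lambda,\mu)&=\{\nu\in\cH(\lambda,\mu):\nu\supseteq\lambda,\ \nu\supseteq\mu\},\\
\Supp^3(\lambda,\mu)&=\{\nu\in\cH(\lambda,\mu):\nu\supseteq\mu\}.
\end{align*}
\end{theorem}

Our convention for factorial Schur polynomials is
$$s_\lambda(x|z)=\frac{\det\big[(x_j-z_1)\cdots(x_j-z_{\lambda_i+n-i})\big]_{i,j}}{\prod_{i<j}(x_i-x_j)}.$$

\begin{lemma}\label{lem:pos}
Let $z_1<z_2<\cdots$ be real numbers.
\begin{enumerate}
\item If $\nu\in\Supp^2(\lambda,\mu)$, then $c_{\lambda,\mu}^\nu(z;z)>0$.
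\item If $\nu\in\Supp^3(\lambda,\mu)$, and $y_j<z_1$ for all $j\leq\lambda_1+n$, then $c_{\lambda,\mu}^\nu(z;y)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The double coefficient is a polynomial with non-negative coefficients in the $z_{i+1}-z_i$ \cite{Gra}. The triple coefficient is a polynomial with non-negative coefficients in the $z_i-y_j$ \cite{MS}. It does not depend on the $y_j$ with $j>\lambda_1+n$, so these may also be taken smaller than $z_1$.
\end{proof}

We use three standard properties of interpolation Macdonald polynomials \cite{Knop,Sahi96,Ok97,Ok98}.
\begin{itemize}
\item[(I1)] $I_\lambda(\bar\kappa)=0$ unless $\kappa\supseteq\lambda$, and $I_\lambda(\bar\lambda)\neq0$.
\item[(I2)] $I_\lambda=P_\lambda+\sum_{\kappa\subsetneq\lambda}b_{\lambda\kappa}P_\kappa$ for some $b_{\lambda\kappa}\in\mathbb Q(q,t)$.
\item[(I3)] $I_\lambda$ is regular at $t=q$, where it equals $s_\lambda(x|1,q,q^2,\dots)$.
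\end{itemize}
Property (I2) is a limiting case of the binomial formula \cite{Ok97}.

\begin{lemma}\label{lem:contain}
Let $g$ be a symmetric polynomial. If $I_\nu$ occurs in $g\cdot I_\mu$, then $\nu\supseteq\mu$.
\end{lemma}

\begin{proof}
Write $gI_\mu=\sum g_\kappa I_\kappa$. Suppose that $\nu$ is minimal with $g_\nu\neq0$ and $\nu\not\supseteq\mu$. No $\kappa\subsetneq\nu$ contains $\mu$, so $g_\kappa=0$ for these $\kappa$. By (I1), evaluation at $\bar\nu$ gives $0=g_\nu I_\nu(\bar\nu)$, which is false.
\end{proof}

\section{Constant Terms of Quivers}\label{sec:quiver}

Let $Q$ be a finite quiver without oriented cycles. Fix a dimension vector $d=(d_v)$ and integers $\theta=(\theta_v)$ indexed by the vertices. Put
$$R=\bigoplus_{u\to v}\operatorname{Hom}(\mathbb C^{d_u},\mathbb C^{d_v}),\qquad H=\prod_vGL_{d_v},\qquad W=\prod_vS_{d_v}.$$
If $U$ is a representation with dimension vector $e$, write $\theta(U)=\theta(e)=\sum_v\theta_ve_v$.

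Take variables $x^v_1,\dots,x^v_{d_v}$ at each vertex, and let $x^\theta=\prod_{v,i}(x^v_i)^{\theta_v}$. Set
$$\phi(z)=\frac{1-tz}{1-z},\qquad \gamma(z)=\prod_{k\geq0}\phi(q^kz).$$
We consider the constant term in the variables $x$,
\begin{equation}\label{eq:CT}
\CT_Q(d,\theta)=\frac1{|W|}\CT\Bigg[x^\theta\,\frac{\prod_{u\to v}\prod_{i,j}\gamma(x^v_i/x^u_j)}{\prod_v\prod_{i\neq j}\gamma(x^v_i/x^v_j)}\Bigg].
\end{equation}
The factors $(1-q^kx^v_i/x^u_j)^{-1}$ and $(1-tq^kx^v_i/x^v_j)^{-1}$ are always expanded as geometric series in the displayed monomial.

To see that this makes sense, give $x_i^v$ a degree that depends only on $v$ and increases along arrows. Let $\mathcal S$ be the ring of series in $x^{\pm1}$ over $\mathbb Q$ that have finitely many terms below any given degree. All series in this section lie in the ring $\mathcal S[[t]]((q))$, on which $\CT$ is defined and is $W$-invariant.

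\begin{theorem}\label{thm:quiver}
Suppose that every representation of $Q$ with dimension vector $d$ has a subrepresentation $U$ with $\theta(U)>0$. Then $\CT_Q(d,\theta)=0$.
\end{theorem}

\subsection{Local motivic Chern classes}
Let $\mathbb T$ be a torus and $X$ a smooth complex $\mathbb T$-variety. The equivariant motivic Chern class assigns to each equivariant morphism $Z\to X$ an element $\MC(Z\to X)\in K_{\mathbb T}(X)[t]$ \cite{BSY,AMSS,FRW}. It is additive over invariant stratifications of $Z$. It commutes with proper push-forward, restriction to open sets and external products. For the identity of $X$ it equals $\sum_i(-t)^i[\Omega^i_X]$. Because of additivity, we may always cut a variety into smooth quasi-projective invariant pieces, and we do so without further mention.

Now let $V$ be a finite-dimensional $\mathbb T$-module without non-zero fixed vectors. Denote by $\wt(V)$ the multiset of characters of its coordinate functions. Then $\MC(Z\to V)$ is a Laurent polynomial on $\mathbb T$ with coefficients in $\mathbb Z[t]$. Define
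\begin{equation}\label{eq:mc}
\mc(Z)=\frac{\MC(Z\to V)}{\prod_{\chi\in\wt(V)}(1-\chi)}.
\end{equation}
This is the local class studied in \cite{Web,FRW}. By the Koszul resolution, it is unchanged if $V$ is replaced by a submodule containing the image of $Z$. If $V'$ is another such module, then
\begin{equation}\label{eq:product}
\mc(Z\times V')=\mc(Z)\prod_{\chi\in\wt(V')}\phi(\chi).
\end{equation}
The next lemma is a form of the Newton polytope property of these classes \cite{FRW}.

\begin{lemma}\label{lem:integral}
Write the characters of $\mathbb T$ as monomials in $q$ and $x$. If no $\chi\in\wt(V)$ involves a negative power of $q$, then neither does $\MC(Z\to V)$.
\end{lemma}

\begin{proof}
By additivity, equivariant compactification and resolution of singularities, we may assume that $Z$ is smooth and proper over $V$. The fixed locus $Z^{\mathbb T}$ lies over $0$, so it is complete.

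By localization and Riemann--Roch, $\mc(Z)$ is a sum of integrals over the components of $Z^{\mathbb T}$. Characters enter these integrals only through factors $\phi(\chi e^\xi)$. Here $\chi\neq1$ is a conormal character and $\xi$ is a corresponding Chern root. Every Taylor coefficient of $\phi(\chi e^\xi)$ in $\xi$ is a polynomial in $t$ and $1/(1-\chi)$.

For any character $\chi\neq1$, the function $1/(1-\chi)$ has no pole along $q=0$. Hence $\mc(Z)$ has none. The denominator in \eqref{eq:mc} is a polynomial in $q$, and the lemma follows.
\end{proof}

\subsection{Cylinders}
Let $\cO=\mathbb C[[s]]$ and $K=H(\cO)$. Let $\mathbb T$ be the product of the diagonal torus of $H$ with the group $\mathbb C^*$ that rescales $s$. We choose the coordinates $(q,x)$ on $\mathbb T$ as follows. On matrices from vertex $u$ to vertex $v$, the function ``coefficient of $s^k$ in the entry $(i,j)$'' has character
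\begin{equation}\label{eq:char}
q^k\,x^v_i/x^u_j.
\end{equation}

Given a coordinate subspace $U=\bigoplus_vU_v$ of $\bigoplus_v\mathbb C^{d_v}$, let $K_U\subseteq K$ and $\cL_U\subseteq R(\cO)$ consist of the elements that preserve $U$ modulo $s$. Let $W_U\subseteq W$ be the stabilizer of $U$. For $U=0$ we recover $K$, $R(\cO)$ and $W$. Put
$$\Delta_U=\prod_\chi\phi(\chi)^{-1},$$
where $\chi$ runs over the characters of the off-diagonal coordinates on the Lie algebra of $K_U$. Thus $\Delta_0$ is the inverse of the denominator in \eqref{eq:CT}.

A \emph{lattice} is a subspace of $R(\mathbb C((s)))$ defined by a lower bound on the order in $s$ of each matrix entry. A \emph{$K_U$-cylinder} is a variety $Z$ with an equivariant morphism
$$Z\longrightarrow\cL_U/\cL.$$
Here $\cL\subseteq\cL_U$ is a $K_U$-stable lattice, and $K_U\rtimes\mathbb C^*$ acts on $Z$ through a finite-dimensional quotient. Define
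\begin{equation}\label{eq:ell}
m(Z)=\mc(Z)\prod_{\chi\in\wt(\cL)}\phi(\chi),\qquad
\ell_U(Z)=\frac1{|W_U|}\CT\big[x^\theta\,m(Z)\,\Delta_U\big].
\end{equation}

We may replace $\cL$ by a smaller lattice $\cL'$ and pull $Z$ back. As a $\mathbb T$-variety the pull-back is $Z\times\cL/\cL'$, so $m(Z)$ does not change, by \eqref{eq:product}. The invariant $\ell_U$ is additive in $Z$, and Lemma \ref{lem:integral} gives
\begin{equation}\label{eq:integral}
\ell_U(Z)\in\mathbb Q[[q,t]].
\end{equation}
Taking $U=0$, $\cL=R(\cO)$ and $Z$ a point, we obtain
\begin{equation}\label{eq:point}
\ell_0(\mathrm{pt})=\CT_Q(d,\theta).
\end{equation}

\begin{lemma}\label{lem:induce}
For every $K_U$-cylinder $Z$, the induced variety $K\times_{K_U}Z$ is a $K$-cylinder, and
$$\ell_0(K\times_{K_U}Z)=\ell_U(Z).$$
\end{lemma}

\begin{proof}
Before inducing, we shrink $\cL$ to $s^NR(\cO)$, which is $K$-stable. Put $V=R(\cO)/\cL$ and $Y=K/K_U$, so that $Y$ is a product of Grassmannians. The variety $K\times_{K_U}Z$ maps equivariantly to $Y\times V$, and hence to $V$.

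Over the big cell $Y^\circ$ around the base point, the map to $Y\times V$ is $\mathbb T$-equivariantly isomorphic to $Y^\circ\times Z\to Y^\circ\times V$. The other fixed points of $Y$ are $W$-translates of the base point. Localization for the proper map $Y\times V\to V$ therefore gives
$$m(K\times_{K_U}Z)=\sum_{w\in W/W_U}w\Big(m(Z)\prod_{\chi\in\wt(Y^\circ)}\phi(\chi)\Big).$$
The characters in $\wt(Y^\circ)$ are those of the coordinates on $\operatorname{Lie}K/\operatorname{Lie}K_U$. Hence
$$m(K\times_{K_U}Z)\,\Delta_0=\sum_{w\in W/W_U}w\big(m(Z)\,\Delta_U\big).$$
After a common $W$-invariant factor is removed, this is an identity of Laurent polynomials. So it holds in $\mathcal S[[t]]((q))$. Multiply by the $W$-invariant monomial $x^\theta$ and take constant terms.
\end{proof}

\begin{lemma}\label{lem:shift}
Let $U'$ be the coordinate subspace complementary to $U$. For every $K_U$-cylinder $Z$ there is a $K_{U'}$-cylinder $Z'$ such that
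$$\ell_U(Z)=q^{\theta(U)}\,\ell_{U'}(Z').$$
\end{lemma}

\begin{proof}
Let $g\in H(\mathbb C((s)))$ act as $s$ on $U$ and as $1$ on $U'$. Conjugation by $g$ multiplies the blocks $U'\to U$ by $s$ and divides the blocks $U\to U'$ by $s$. So it carries $\cL_U$ onto $\cL_{U'}$, and $K_U\rtimes\mathbb C^*$ onto $K_{U'}\rtimes\mathbb C^*$. Let $Z'$ be $Z$ with its structure transported by $g$.

The element $g$ normalizes $\mathbb T$. By \eqref{eq:char}, its effect on characters is the substitution $\sigma$ that multiplies $x^v_i$ by $q$ if the $i$-th basis vector at $v$ lies in $U$, and fixes the other variables. Thus $\sigma$ sends the Laurent polynomial $\MC(Z\to\cL_U/\cL)$ to the one for $Z'$. It also sends each of the remaining factors of $m(Z)\Delta_U$ to the corresponding factor of $m(Z')\Delta_{U'}$.

Each denominator is of the form $1-\chi$ or $1-t\chi$, and is expanded in powers of $\chi$ both before and after the substitution. Therefore $\sigma$ matches the two expansions term by term. It fixes the terms that do not involve $x$, and $\sigma(x^\theta)=q^{\theta(U)}x^\theta$. Since $W_U=W_{U'}$, the lemma follows.
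\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quiver}]
For two subrepresentations of $r\in R$, we have
$$\theta(U_1+U_2)+\theta(U_1\cap U_2)=\theta(U_1)+\theta(U_2).$$
So the subrepresentations maximizing $\theta$ are closed under intersection. Let $U(r)$ be the smallest one. By hypothesis, $\theta(U(r))>0$.

For each dimension vector $e\le d$ with $\theta(e)>0$, fix a coordinate subspace $U_e$ of dimension $e$. Let $H_e\subseteq H$ be its stabilizer, and put $R_e=\{r\in R:U(r)=U_e\}$. This set is constructible and $H_e$-stable. By the uniqueness of $U(r)$, the map
$$\coprod_eH\times_{H_e}R_e\longrightarrow R$$
is bijective. We work over $\mathbb C$, so it is an isomorphism over each stratum of some $H$-invariant stratification of $R$.

Let $Z$ be any $K$-cylinder. We may assume that its lattice is contained in $sR(\cO)$, so that reduction modulo $s$ gives a map $Z\to R$. The preimage $Z_e$ of $R_e$ is a $K_{U_e}$-cylinder. By the previous paragraph, $Z$ is piecewise isomorphic to $\coprod_eK\times_{K_{U_e}}Z_e$. We apply Lemma \ref{lem:induce}, then Lemma \ref{lem:shift}, then Lemma \ref{lem:induce} again:
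\begin{equation}\label{eq:contract}
\ell_0(Z)=\sum_e\ell_{U_e}(Z_e)=\sum_eq^{\theta(e)}\,\ell_{U_e'}(Z_e')=\sum_eq^{\theta(e)}\,\ell_0\big(K\times_{K_{U'_e}}Z'_e\big).
\end{equation}

By \eqref{eq:integral}, the values of $\ell_0$ on all $K$-cylinders generate an ideal $\mathfrak a$ of $\mathbb Q[[q,t]]$. Every exponent $\theta(e)$ in \eqref{eq:contract} is at least $1$, so $\mathfrak a\subseteq q\mathfrak a$. Hence $\mathfrak a=0$, and the theorem follows from \eqref{eq:point}.
\end{proof}

\section{The Macdonald Case}\label{sec:mac}

For a symmetric series $g$ in $y_1,\dots,y_j$, put
$$\langle g\rangle_j=\frac1{j!}\CT_y\Big[g(y)\prod_{a\neq b}\gamma(y_a/y_b)^{-1}\Big].$$
All coefficients are expanded as power series in $q$ and $t$. By \cite[VI.9]{Mac}, $\langle P_\kappa(y)P_{\kappa'}(y^{-1})\rangle_j$ is non-zero exactly when $\kappa=\kappa'$. The Cauchy identity \cite[VI.4]{Mac} reads
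$$\prod_{i,a}\gamma(x_i/y_a)=\sum_\kappa b_\kappa P_\kappa(x)P_\kappa(y^{-1}),\qquad b_\kappa\neq0.$$
Together they show that, for a partition $\kappa$ with at most $j$ parts,
\begin{equation}\label{eq:raise}
\Big\langle P_\kappa(y_1,\dots,y_j)\prod_{i\leq j+1}\prod_{a\leq j}\gamma(x_i/y_a)\Big\rangle_j=C\cdot P_\kappa(x_1,\dots,x_{j+1}),\qquad C\neq0.
\end{equation}
Alternating \eqref{eq:column} and \eqref{eq:raise} gives the integral representation of Awata, Odake and Shiraishi \cite{AOS}. We use it three times in the next proof.

\begin{prop}\label{prop:horn}
For $\lambda,\mu\in\mathbb S$,
$$\Lambda_\lambda\cdot\Lambda_\mu\subseteq\Span\{P_\nu:\nu\in\cH(\lambda,\mu)\}.$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:mono}, it is enough to prove the following for all $\lambda,\mu,\nu\in\mathbb S$: if $P_\nu$ occurs in $P_\lambda P_\mu$, then $\nu\in\cH(\lambda,\mu)$. Put $(\lambda^1,\lambda^2,\lambda^3)=(\lambda,\mu,\nu^*)$. Then $|\lambda^1|+|\lambda^2|+|\lambda^3|=0$, and orthogonality gives
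\begin{equation}\label{eq:triple}
\langle P_{\lambda^1}P_{\lambda^2}P_{\lambda^3}\rangle_n\neq0.
\end{equation}

Let $Q$ be the star-shaped quiver with central vertex $o$ and three legs
$$(i,1)\to(i,2)\to\cdots\to(i,n-1)\to o,\qquad i=1,2,3.$$
Define
$$d_{(i,j)}=j,\quad d_o=n,\qquad\theta_{(i,j)}=\lambda^i_j-\lambda^i_{j+1},\quad\theta_o=\lambda^1_n+\lambda^2_n+\lambda^3_n.$$
We evaluate \eqref{eq:CT} one vertex at a time, starting from the end of each leg. At the vertex $(i,j)$, the factor $x^\theta$ adds $\theta_{(i,j)}$ columns of length $j$, by \eqref{eq:column}. The constant term at this vertex then adds a variable, by \eqref{eq:raise}. So the $i$-th leg contributes a non-zero multiple of $P_{\lambda^i}(x^o)/(x^o_1\cdots x^o_n)^{\lambda^i_n}$. It follows that $\CT_Q(d,\theta)$ is a non-zero multiple of \eqref{eq:triple}.

By Theorem \ref{thm:quiver}, some representation satisfies $\theta(U)\leq0$ for all of its subrepresentations $U$. This is an open condition, so we may take all its arrows to be injective. It then consists of three complete flags $F^1,F^2,F^3$ in $\mathbb C^n$. A subspace $S\subseteq\mathbb C^n$ gives the subrepresentation with spaces $S\cap F^i_j$. Summation by parts turns its inequality into
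\begin{equation}\label{eq:ss}
\sum_{i=1}^3\sum_{j=1}^n\lambda^i_j\big(\dim S\cap F^i_j-\dim S\cap F^i_{j-1}\big)\leq0.
\end{equation}

An $r$-subset $J=\{j_1<\dots<j_r\}$ of $\{1,\dots,n\}$ and a flag $F$ define the Schubert variety $\{S:\dim S\cap F_{j_k}\geq k\text{ for all }k\}$ in the Grassmannian of $r$-planes. Suppose that the classes attached to $J_1,J_2,J_3$ have non-zero product. Then the three Schubert varieties for $F^1,F^2,F^3$ have a common point $S$, and \eqref{eq:ss} yields
$$\sum_{i=1}^3\sum_{j\in J_i}\lambda^i_j\leq0.$$
By Klyachko's theorem \cite{Kly}, these inequalities and the trace condition imply that there are Hermitian matrices with spectra $\lambda^1,\lambda^2,\lambda^3$ and sum zero. Thus $\nu\in\cH(\lambda,\mu)$.
\end{proof}

Call a family $\{G_\lambda\}_{\lambda\in\mathbb P}$ of symmetric Laurent polynomials \emph{triangular} if $G_\lambda\in\Lambda_\lambda$ and the coefficient of $P_\lambda$ in $G_\lambda$ is $1$.

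\begin{prop}\label{prop:triangular}
Let $\{G_\lambda\}$ and $\{G'_\lambda\}$ be triangular families. Suppose that $G'_\lambda G_\mu$ is a finite sum $\sum_\nu g_\nu G_\nu$. Then $g_\nu\neq0$ implies $\nu\in\cH(\lambda,\mu)$.
\end{prop}

\begin{proof}
Choose $\nu'\supseteq\nu$ maximal with $g_{\nu'}\neq0$. By triangularity, the coefficient of $P_{\nu'}$ in $G'_\lambda G_\mu$ is $g_{\nu'}$. Proposition \ref{prop:horn} gives $\nu'\in\cH(\lambda,\mu)$, and Lemma \ref{lem:mono} gives $\nu\in\cH(\lambda,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf The direction ``$\subseteq$''.} By (I2) and the homogeneity of $P_\kappa$, the families $\{P_\lambda\}$, $\{I_\lambda(x)\}$ and $\{I_\lambda(x;a)\}$ are triangular. By Proposition \ref{prop:triangular}, all three supports lie in $\cH(\lambda,\mu)$.

If $i=1$, then $|\nu|=|\lambda|+|\mu|$ by homogeneity. If $i=3$, then $\nu\supseteq\mu$ by Lemma \ref{lem:contain}. If $i=2$, that lemma applies to both factors. Now use Theorem \ref{thm:classical}.

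\medskip\noindent
{\bf The direction ``$\supseteq$''.} The bases involved are unitriangular with respect to the monomial symmetric polynomials and are regular at $t=q$. So all the coefficients may be specialized to $t=q$. Then $f_{\lambda,\mu}^\nu$ becomes $c_{\lambda,\mu}^\nu$, which settles $i=1$.

By (I3), $f_{\lambda,\mu}^\nu(a)$ becomes $c_{\lambda,\mu}^\nu(z;y)$ with $z_j=q^{j-1}$ and $y_j=aq^{j-1}$. Let $q>1$ be real. Take $a=1$ if $i=2$, and $a=-1$ if $i=3$. By Lemma \ref{lem:pos}, the value is positive for every $\nu\in\Supp^i(\lambda,\mu)$.
\end{proof}

\section{The Jack Case}\label{sec:jack}

Let $P^{(\alpha)}_\lambda(u)$ be the monic Jack polynomial in $u=(u_1,\dots,u_n)$. For $\kappa\in\mathbb P$, put $u(\kappa)_i=\kappa_i+(n-i)/\alpha$. The \emph{interpolation Jack polynomial} $I^{(\alpha)}_\lambda(u)$ is the symmetric polynomial with top degree part $P^{(\alpha)}_\lambda$ that vanishes at $u(\kappa)$ for $\kappa\not\supseteq\lambda$ \cite{KS,OO}. The shifted Jack polynomials of \cite{AF} differ from these by a shift of the variables and non-zero scalars, which do not affect supports.

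For a new variable $b$, write $u-b=(u_1-b,\dots,u_n-b)$ and expand
\begin{equation}\label{eq:jack}
I^{(\alpha)}_\lambda(u-b)\cdot I^{(\alpha)}_\mu(u)=\sum_{\nu\in\mathbb P}g_{\lambda,\mu}^\nu(b)\cdot I^{(\alpha)}_\nu(u).
\end{equation}
The triple coefficients are the $g_{\lambda,\mu}^\nu(b)$, and the double coefficients are the $g_{\lambda,\mu}^\nu(0)$. The single coefficients are the structure constants of the $P^{(\alpha)}_\lambda$. They are the terms of \eqref{eq:jack} with $|\nu|=|\lambda|+|\mu|$.

\begin{proof}[Proof of Theorem \ref{thm:other}(1)]
Fix real numbers $\alpha>0$ and $b$, and put $t=q^{1/\alpha}$ and $a=q^b$. Then $\bar\kappa=q^{u(\kappa)}$. It is known \cite{Knop,Ok98} that $I^{(\alpha)}_\lambda(u(\lambda))\neq0$ and that
$$\lim_{q\to1}(q-1)^{-|\lambda|}I_\lambda(q^u)=I^{(\alpha)}_\lambda(u).$$
Consequently $(q-1)^{-|\lambda|}I_\lambda(q^u;a)$ tends to $I^{(\alpha)}_\lambda(u-b)$.

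Evaluate \eqref{eq:main} at the points $\bar\kappa$ with $|\kappa|\leq|\lambda|+|\mu|$, and divide by $(q-1)^{|\lambda|+|\mu|}$. This gives a triangular linear system for the numbers $(q-1)^{|\nu|-|\lambda|-|\mu|}f_{\lambda,\mu}^\nu(a)$. As $q\to1$, it converges to the invertible system obtained by evaluating \eqref{eq:jack} at the points $u(\kappa)$. Hence
$$g_{\lambda,\mu}^\nu(b)=\lim_{q\to1}(q-1)^{|\nu|-|\lambda|-|\mu|}f_{\lambda,\mu}^\nu(q^b).$$
By Theorem \ref{thm:main}, the $i$-th Jack support is contained in $\Supp^i(\lambda,\mu)$.

Conversely, at $\alpha=1$ we have $I^{(1)}_\lambda(u)=s_\lambda(u|0,1,2,\dots)$. So $g_{\lambda,\mu}^\nu(b)$ specializes to $c_{\lambda,\mu}^\nu(z;y)$ with $z_j=j-1$ and $y_j=j-1+b$. The single coefficients become the LR-coefficients. For the double and triple coefficients, apply Lemma \ref{lem:pos} with $b=0$ and with $b=-\lambda_1-n$, respectively.
\end{proof}

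\section{The $BC$ Case}\label{sec:BC}

Let $\mathcal B$ be the ring of symmetric Laurent polynomials that are invariant under each inversion $x_i\mapsto x_i^{-1}$. Okounkov \cite{OkBC} constructed a basis $\{B_\lambda(x;\tau)\}_{\lambda\in\mathbb P}$ of $\mathcal B$ that depends on $q$, $t$ and one further parameter $\tau$. We use the symmetric normalization of Rains \cite{Rains}. The top degree part of $B_\lambda(x;\tau)$ is $P_\lambda(x)$. Its value at $x=\tau\bar\kappa$ is zero for $\kappa\not\supseteq\lambda$ and non-zero for $\kappa=\lambda$.

The triple coefficients are defined by
$$B_\lambda(x;\tau')\cdot B_\mu(x;\tau)=\sum_{\nu\in\mathbb P}h_{\lambda,\mu}^\nu(\tau;\tau')\cdot B_\nu(x;\tau).$$
The double coefficients are obtained by setting $\tau'=\tau$. The single coefficients are the terms with $|\nu|=|\lambda|+|\mu|$, and these equal $f_{\lambda,\mu}^\nu$.

\begin{lemma}\label{lem:BC}
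The family $\{B_\lambda(x;\tau)\}$ is triangular.
\end{lemma}

\begin{proof}
Rains \cite[Section 6]{Rains} lifts $B_\lambda$ to a symmetric function and shows that its expansion in Macdonald functions involves only partitions contained in $\lambda$. Thus $B_\lambda(x;\tau)$ is a linear combination of the polynomials $P_\kappa(x_1,\dots,x_n,x_1^{-1},\dots,x_n^{-1})$ with $\kappa\subseteq\lambda$. By \cite[VI.7]{Mac},
$$P_\kappa(x,x^{-1})=\sum_{\rho\subseteq\kappa}P_\rho(x)\,P_{\kappa/\rho}(x^{-1}).$$
The factor $P_{\kappa/\rho}(x^{-1})$ is a polynomial in the $e_r(x^{-1})=e_{n-r}(x)/e_n(x)$. By the Pieri rule and \eqref{eq:column}, multiplication by $e_r(x^{-1})$ does not increase any part of the index. So it preserves $\Lambda_\lambda$, and $B_\lambda\in\Lambda_\lambda$. The coefficient of $P_\lambda$ is $1$ by our normalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:other}(2)]
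The single case is part of Theorem \ref{thm:main}. By Lemma \ref{lem:BC} and Proposition \ref{prop:triangular}, the double and triple supports lie in $\cH(\lambda,\mu)$. The proof of Lemma \ref{lem:contain} applies to $\mathcal B$, with the points $\tau\bar\kappa$ in place of $\bar\kappa$. So Theorem \ref{thm:classical} gives the inclusion ``$\subseteq$''.

At $t=q$, the vanishing conditions show that
$$B_\lambda(x;\tau)=s_\lambda(x_1+x_1^{-1},\dots,x_n+x_n^{-1}|z),\qquad z_j=\tau q^{j-1}+\tau^{-1}q^{1-j}.$$
For real $q,\tau>1$, the sequence $z$ is positive and increasing. The sequence attached to $\tau'=-\tau$ is $-z$. Lemma \ref{lem:pos} now gives the inclusion ``$\supseteq$''.
\end{proof}

\section{Horn's Inequalities and Saturation}\label{sec:horn}

For an $r$-subset $I=\{i_1<\dots<i_r\}$ of $\{1,\dots,n\}$, let $p(I)=(i_r-r,\dots,i_1-1)$. Call $(I,J,K)$ a \emph{Horn triple} if $|I|=|J|=|K|$ and $c_{p(I),p(J)}^{p(K)}>0$. We allow $r=n$.

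\begin{theorem}\label{thm:horn}
Let $\lambda,\mu,\nu\in\mathbb P$, and consider the Macdonald, Jack or $BC$ family. The triple coefficient indexed by $(\lambda,\mu,\nu)$ is non-zero if and only if $\nu\supseteq\mu$ and
\begin{equation}\label{eq:horn}
\sum_{k\in K}\nu_k\leq\sum_{i\in I}\lambda_i+\sum_{j\in J}\mu_j\qquad\text{for every Horn triple }(I,J,K).
\end{equation}
The double coefficient is non-zero if and only if, in addition, $\nu\supseteq\lambda$. The single coefficient is non-zero if and only if \eqref{eq:horn} holds and $|\nu|=|\lambda|+|\mu|$.
\end{theorem}

\begin{proof}
By results of Friedland \cite{Fri} and Fulton \cite{Ful}, the inequalities \eqref{eq:horn} hold exactly when $\nu\in\cH(\lambda,\mu)$. Combine this with Theorems \ref{thm:main}, \ref{thm:other} and \ref{thm:classical}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sat}]
All the conditions in Theorem \ref{thm:horn} are homogeneous in $(\lambda,\mu,\nu)$. This proves (1).

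For (2), we only need to test whether $\nu\in\cH(\lambda,\mu)$. This holds if and only if there is a weakly decreasing real sequence $\lambda'$, with $\lambda'_i\leq\lambda_i$ for all $i$, such that $\lambda',\mu,\nu$ are the spectra of Hermitian matrices satisfying $A'+B=C$. Indeed, in one direction take $A'=C-B$ and use the monotonicity of eigenvalues. In the other, raise the eigenvalues of $A'$.

Such matrices exist exactly when there is a real hive with boundary $(\lambda',\mu,\nu)$ \cite{KT,KT01}. With $\lambda'$ and the entries of the hive as unknowns, this is a linear program with $O(n^2)$ constraints. Its matrix has entries $0,\pm1$. By Tardos's theorem \cite{Tar}, feasibility can be decided in strongly polynomial time.
\end{proof}

\end{document}
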